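\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\aD}{\mathcal{D}}
\newcommand{\aE}{\mathcal{E}}
\newcommand{\aG}{\mathcal{G}}
\newcommand{\aL}{\mathcal{L}}
\newcommand{\aM}{\mathcal{M}}
\newcommand{\aO}{\mathcal{O}}
\newcommand{\aP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\phat}{^{\scriptscriptstyle\wedge}_{p}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Eul}{Eul}

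\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\begin{document}

\title[The determinant of the cyclotomic trace]
{The determinant of the cyclotomic trace for CM fields and totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Fix an odd prime $p$ and a CM field $E$. We prove a $p$-adic
counterpart of Borel's theorem on regulators: for every $n$, the
product of the determinants of the cyclotomic trace of $\aO_E$ in
degrees $1,3,\dotsc,2n-1$ is given by an exact formula in values of
$p$-adic $L$-functions. When these determinants are non-zero, as
Leopoldt and Schneider conjectured, we deduce the $p$-adic Beilinson
conjecture for $E$ and its maximal real subfield. If also $p$ is
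unramified in $E$, we deduce the $p$-part of Lichtenbaum's conjecture
on the orders of their $K$-groups. No condition is placed on the
Galois group of $E$. The proof rests on a formula for the residue of
the $p$-adic zeta function of a convex cone.
\end{abstract}

\maketitle

\section{Introduction}

Much of our knowledge of the algebraic $K$-theory of a number ring
$\aO$ comes from two maps. The first is the real regulator.
Borel~\cite{Bor74,Bor77} proved that it embeds $K_{2m-1}(\aO)$ modulo
torsion as a lattice whose covolume is a rational multiple of a zeta
value, and Lichtenbaum~\cite{Lic} conjectured that the rational factor
is a ratio of orders of $K$-groups. The second is the cyclotomic trace
\[
\tau\colon K(\aO)\phat\longrightarrow TC(\aO)\phat .
\]

Blumberg and Mandell identified the fiber of $\tau$ by means of
Tate--Poitou duality~\cite{BM20}. For $\aO=\bZ$ they split the fiber
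sequence into eigenspectra. At primes satisfying the Kummer--Vandiver
condition, they showed that on the summands carrying Borel's classes,
$\tau$ is multiplication by values of the Kubota--Leopoldt
$L$-function~\cite[\S5]{BM}. That description ultimately depends on
cyclotomic units. A general number field has no known supply of
elements that could replace them, and the corresponding formula for
$\tau$ has remained a conjecture. This paper concerns that formula for
arbitrary CM fields and totally real fields.

From now on $p$ is an odd prime, $E$ is a CM field, $F$ is its maximal
real subfield, $d=[F:\bQ]$, and $\chi$ is the quadratic character of
$E/F$. For $m\geq 2$ the group $K_{2m-1}(\aO_E)$ has rank $d$, and
$\tau$ carries it into a $d$-dimensional eigenspace of
$\pi_{2m-1}TC(\aO_E)\phat[1/p]$. Let $R_{m,p}$ be the determinant of
this map and $R_{m,\infty}$ the determinant of the real regulator on
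the same basis. Put
\[
\aL_{m,\infty}=L(m,\chi^{m-1}),\qquad
\aL_{m,p}=\frac{L_p(m,\chi^{m-1}\omega^{1-m})}
{\prod_{\fp\mid p}\bigl(1-\chi^{m-1}(\fp)N\fp^{-m}\bigr)},
\]
where the $L$-functions are taken over $F$ and $\omega$ is the
Teichm\"uller character. For $m=1$ we use the regulators of Leopoldt
and Dirichlet and the residues of the zeta functions. Precise
definitions are in Section~\ref{sec:review}. By the theorems of
Dirichlet and Borel, $q_m=\aL_{m,\infty}/R_{m,\infty}$ is a non-zero
algebraic number. The \emph{$p$-adic Beilinson conjecture} of
Perrin-Riou~\cite{Per}, in the form given by Besser, Buckingham, de Jeu,
and Roblot~\cite{BBJR}, asserts that
\begin{equation}\label{eq:conj}
\aL_{m,p}=q_m\,R_{m,p}.
\end{equation}
Our main theorem proves the product of the first $n$ of these
identities, with no hypothesis.

\begin{thm}\label{thm:main}
For every CM field $E$, every odd prime $p$, and every $n\geq1$,
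\[
\prod_{m=1}^{n}\aL_{m,p}=\prod_{m=1}^{n}q_m\,R_{m,p}.
\]
\end{thm}

We say that $\tau$ is \emph{rationally injective} in a given degree if
it is injective on that homotopy group after inverting $p$. In degree
$2m-1$ this means that $R_{m,p}\neq0$. It is conjectured always to
hold, by Leopoldt for $m=1$ and by Schneider~\cite{Sch} for $m\geq2$.

\begin{thm}\label{thm:beilinson}
If the cyclotomic trace of $\aO_E$ is rationally injective in degrees
less than $2n-1$, then the $p$-adic Beilinson conjecture~\eqref{eq:conj}
holds for all $m\leq n$.
\end{thm}

Lichtenbaum's conjecture for a number field $K$ and $n\geq2$ states
that, up to sign and a power of $2$, the leading coefficient of the
zeta function at $1-n$ is
\begin{equation}\label{eq:licht}
\zeta_K^{*}(1-n)=\frac{\#K_{2n-2}(\aO_K)}{\#K_{2n-1}(\aO_K)_{\tors}}\,\Reg_n(K).
\end{equation}
The quotient of the two sides is rational by~\cite{Bor77}. The
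\emph{$p$-part} of the conjecture says that this quotient is a $p$-adic
unit.

\begin{thm}\label{thm:licht}
Suppose that $p$ is unramified in $E$ and that the cyclotomic trace of
$\aO_E$ is rationally injective in degrees at most $2n-1$. Then the
$p$-part of~\eqref{eq:licht} holds for $E$ and for $F$.
\end{thm}

We have not been able to remove the injectivity hypothesis from the
last two theorems. It amounts to the non-vanishing of finitely many
$p$-adic $L$-values, and so, when true, it can be confirmed by a finite
computation. In Section~\ref{sec:hyp} we give a sufficient condition in
terms of $n$ rational numbers, and an infinite family of non-abelian
fields for which \eqref{eq:conj} follows for all $m$ at $p=3$.

The identity~\eqref{eq:conj} is Colmez's theorem~\cite{Col} when
$m=1$. For $m\geq2$ it was known for abelian fields, where it follows
from work of Beilinson and Coleman, and it had been tested numerically
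for some others~\cite{BBJR}. Lichtenbaum's conjecture was known away
from $2$ for totally real fields when $n$ is even, so that there is no
regulator~\cite{Wil}, and for abelian fields~\cite{KNF,HK03}. There are
also results for abelian extensions of imaginary quadratic
fields~\cite{JL}. As far as we know, all earlier cases involving a
higher regulator depend on cyclotomic or elliptic units.

We use instead the fundamental class of an arithmetic manifold attached
to a division algebra, as Borel did in~\cite{Bor77}. Huber and
Kings~\cite{HK11} proposed a $p$-adic treatment of Borel's argument and
identified the relevant $p$-adic cohomology classes. What has been
missing is a way to evaluate those classes on the fundamental class. We
do this by realizing the manifold as a quotient of a convex cone. The
zeta function of the cone is a sum of products of Hecke $L$-functions
(Section~\ref{sec:cone}). We show that it has a $p$-adic interpolation
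whose residue is the $p$-adic volume of the manifold
(Theorem~\ref{thm:residue}). For $n=1$ this recovers Colmez's formula.
The interpolation uses a variant of the Eisenstein cocycle of
Sczech~\cite{Scz} and Nori~\cite{Nor}, in the topological spirit of
Beilinson--Kings--Levin~\cite{BKL}. Complex special values of zeta
functions of such cones were studied by Satake~\cite{Sat}.

\subsection*{Conventions}
We fix embeddings of $\bar\bQ$ in $\bC$ and in $\bC_p$, and use them to
regard algebraic numbers as elements of both fields. The letter $v$
stands for $\infty$ or $p$, and $\bC_\infty=\bC$. We compute group
cohomology with homogeneous cochains. We write $\iota$ for contraction
with the Euler vector field of a vector space.

\section{A review of the regulators and the $L$-functions}\label{sec:review}

Choose an ordered CM type $\Sigma$, that is, one embedding
$E\to\bar\bQ$ from each conjugate pair. Let $m\geq2$.
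By~\cite{Bor74}, the group $K_{2m-1}(\aO_E)$ has rank $d$, and complex
conjugation acts on it rationally by $(-1)^{m-1}$. Choose a basis
$\xi_{m,1},\dotsc,\xi_{m,d}$ modulo torsion. Let
\[
r_{m,\infty}\colon K_{2m-1}(\bC)\to(2\pi i)^{m-1}\bR,\qquad
r_{m,p}\colon K_{2m-1}(\aO_k)\to H^1(k,\bQ_p(m))\cong k
\]
be Beilinson's regulator and, for $k$ finite over $\bQ_p$, the \'etale
regulator followed by the Bloch--Kato logarithm. Both are normalized as
Chern characters. Their signs are chosen, depending only on $m$, so
that the known abelian cases of~\eqref{eq:conj} hold as written. Define
\[
R_{m,v}=\det\bigl(r_{m,v}(\sigma\xi_{m,j})\bigr)_{\sigma\in\Sigma,\ 1\leq j\leq d}.
\]
For $m=1$, choose a basis $\epsilon_1,\dotsc,\epsilon_{d-1}$ of the
totally positive units of $F$, and let
$R_{1,v}=\det(\log_v\sigma\epsilon_j)$, with the last $\sigma$ omitted.

By Hesselholt--Madsen~\cite{HM97,HM03}, the spectrum
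$K(\aO_E\otimes\bZ_p)\phat$ is the connective cover of
$TC(\aO_E)\phat$, and $r_{m,p}$ identifies
$\pi_{2m-1}TC(\aO_E)\phat[1/p]$ with $E\otimes\bQ_p$. In these terms
$R_{m,p}$ is the determinant of $\tau$, as described in the
introduction.

We need the description of the regulators by differential forms.
Suppose that a group $\Gamma$ acts by affine maps on a convex open set
in a real vector space, or by affine maps with $p$-adically integral
coefficients on the open polydisc $\{|t_i|<p\}$ over $\bC_p$. The
Poincar\'e lemma holds for smooth forms in the first case and for rigid
analytic forms in the second. A closed invariant $j$-form $\theta$
therefore has a class $[\theta]_v\in H^j(\Gamma;\bC_v)$, and wedge
products go to cup products. For any invariant $j$-form $\theta$ and a
base point $x_0$, with integral coordinates if $v=p$, define a cochain
by integration over affine simplices:
\begin{equation}\label{eq:simplex}
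\bigl({\textstyle\int}\theta\bigr)(g_0,\dotsc,g_j)=\int_{\Delta(g_0x_0,\dotsc,g_jx_0)}\theta .
\end{equation}
For $v=p$ we integrate the power series term by term. The result
converges because the integral of a monomial of degree $N$ over the
standard $j$-simplex has $p$-adic absolute value bounded by a
polynomial in $N$. Stokes' theorem gives $d\int\theta=\int d\theta$,
and when $\theta$ is closed, $\int\theta$ represents $[\theta]_v$
(cf.~\cite{Dup}).

Let $\theta_m=\tr\bigl((x^{-1}dx)^{2m-1}\bigr)$, a closed bi-invariant
form on $GL_N$. The first part of the following theorem is the
comparison of the Borel and Beilinson regulators~\cite{Bur}. The second
is the main theorem of~\cite{HK11}; see~\cite{Tam} for the formulation
with simplices.

\begin{thm}\label{thm:forms}
For $m\geq2$ there are non-zero rational numbers $a_m$ and $a'_m$,
depending only on $m$, with the following properties.
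\begin{enumerate}
\item Let $GL_N(\bC)$ act on positive definite hermitian matrices by
$x\mapsto gxg^*$. The classes $[\theta_m]_\infty$ define a primitive
class on $GL(\bC)$, which induces $a_mr_{m,\infty}$ on $K_{2m-1}(\bC)$.
\item Let $b_m$ be the continuous class on $GL_N(\aO_k)$ corresponding
to $\theta_m$ under Lazard's isomorphism. These classes define a
primitive class on $GL(\aO_k)$, which induces $\frac12a'_mr_{m,p}$ on
$K_{2m-1}(\aO_k)$. Lazard's isomorphism is given by differentiating
locally analytic cochains, and so is inverse to~\eqref{eq:simplex}.
\end{enumerate}
\end{thm}

It will follow from our argument that $a_m=a'_m$, so the exact
normalizations play no role. We set $a_1=a'_1=1$.

Finally we recall the $p$-adic $L$-functions of
Deligne--Ribet~\cite{DR}. Let $\ff$ be an ideal of $\aO_F$ divisible by
$p$, and let $\psi$ be a narrow ray class character unramified outside
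$\ff$. Write $L^{\ff}$ for an $L$-function with the Euler factors at the
primes dividing $\ff$ removed. There is a continuous function
$L_p^{\ff}(s,\psi)$ on $\bZ_p\smallsetminus\{1\}$ with
\begin{equation}\label{eq:DR}
L^{\ff}_p(1-k,\psi)=L^{\ff}(1-k,\psi\omega^{-k})\qquad(k\geq2).
\end{equation}
It is zero unless $\psi$ is totally even. It extends continuously to
$s=1$ if $\psi\neq1$, and has at most a simple pole there if $\psi=1$.
The function $L_p$ is the case $\ff=(p)$. In the definitions of
$\aL_{1,\infty}$ and $\aL_{1,p}$, the $L$-value is replaced by the
residue at $s=1$.

\section{The zeta function of a hermitian cone}\label{sec:cone}

Fix $n\geq1$. Choose a prime of $F$ that splits in $E$. Let $D$ be the
central division algebra of degree $n$ over $E$ with invariants $1/n$
and $-1/n$ at the two primes above it and $0$ elsewhere. By Albert's
theorem, $D$ has a positive involution $*$ extending complex
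conjugation on $E$. Let
\[
V=\{x\in D\mid x^*=x\},\qquad \nu=\Nrd\colon V\to F,\qquad P=N_{F/\bQ}\circ\nu .
\]
The $\bQ$-vector space $V$ has dimension $r=dn^2$, and $P$ is a
homogeneous polynomial of degree $h=dn$. A point of $V_\bR$ is a
$d$-tuple of hermitian $n\times n$ matrices. Let $C\subset V_\bR$ be the
convex cone of positive definite tuples.

Choose a $*$-stable $\aO_E$-order $\aO_D$ in $D$, and put
$L=V\cap\aO_D$ and $\ft=\Trd(L)\subset\aO_F$. Choose a positive integer
$f$, divisible by $2p^2$ and by $\ft$, such that:
\begin{enumerate}
\item[(a)] each prime $\fl\nmid f$ of $F$ is unramified in $E$, and
$(\aO_{D,\fl},*)$ is isomorphic to $M_n(\aO_{E,\fl})$ with the conjugate
transpose;
\item[(b)] at each prime $\fl\mid f$, the valuation of $f$ exceeds that of $\ft$.
\end{enumerate}
Put $\ff=f\ft$ and $X=1+fL$. Let $\Gamma_1$ be the group of elements of
$1+f\aO_D$ of reduced norm $1$, and let $T$ be the group of totally
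positive units of $F$ congruent to $1$ modulo $f$. The torsion-free
group $\Gamma=\Gamma_1\times T$ acts on $V$ by $(g,t)x=tgxg^*$. It acts
with determinant $1$ and preserves $X$, $C$, and $P$.

Since $D$ is a division algebra, $\Gamma_1$ is cocompact in
$SL_n(\bC)^d$. Together with Dirichlet's unit theorem, this shows that
\[
\aM=\Gamma\backslash\{x\in C\mid P(x)=1\}
\]
is a closed aspherical manifold of dimension $r-1$.

\begin{defn}
The zeta function of the cone is
\[
Z(s)=\sum_{x\in\Gamma\backslash(X\cap C)}P(x)^{-s}.
\]
\end{defn}

We evaluate it with Siegel's mass formula. The local ingredient is the
following calculation, of a kind familiar from Igusa's work~\cite{Igu}.

\begin{prop}\label{prop:local}
Let $\fl\nmid f$, let $q=N\fl$, and give $L_\fl$ total measure $1$. Then
\[
\int_{L_\fl}|\nu(x)|^{w}\,dx=\prod_{m=1}^{n}
\frac{1-\chi(\fl)^{m-1}q^{-m}}{1-\chi(\fl)^{m-1}q^{-m-w}} .
\]
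\end{prop}

\begin{proof}
Put $\varepsilon=\chi(\fl)$, $u=\varepsilon/q$, $z=\varepsilon q^{-w}$,
and $c_n=\prod_{m=1}^n(1-\varepsilon u^m)$. Write the integral as
$c_nW_n$. A hermitian matrix is invertible modulo $\fl$ with
probability $c_n$. Counting the possible radicals, it has corank $j$
modulo $\fl$ with probability
$\varepsilon^ju^{j^2}\binom{n}{j}_u\,c_n/c_j$, where $\binom nj_u$ is the
Gaussian binomial coefficient. In that case it is the orthogonal sum of
a unimodular matrix and a uniformizer times a uniformly distributed
hermitian $j\times j$ matrix. Hence
\[
W_n=\sum_{j=0}^n\binom{n}{j}_{\!u}u^{j^2}z^jW_j,\qquad W_0=1 .
\]
This recursion determines $W_n$. By the Durfee square identity, its
solution is $W_n=\prod_{m=1}^n(1-zu^m)^{-1}$.
\end{proof}

\begin{thm}\label{thm:siegel}
There is a non-zero rational number $\kappa$ such that
\[
Z(s)=\kappa\sum_{\psi}\prod_{m=1}^{n}L^{\ff}(s-n+m,\psi\chi^{m-1}),
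\]
where $\psi$ runs over the characters of the narrow ray class group of
$F$ modulo $\ff$.
\end{thm}

\begin{proof}
For totally positive $a\in F$, let $V_a$ be the variety $\nu(x)=a$, and
let $M(a)$ be the number of $\Gamma_1$-orbits in $V_a(F)\cap X\cap C$.
Let $\alpha_\fl(a)$ be the volume of $V_a(F_\fl)\cap X_\fl$ for the form
$dx/d\nu$. Thus $\alpha_\fl$ is the density of the pushforward along
$\nu$ of Haar measure on $X_\fl$. We claim that
\begin{equation}\label{eq:mass}
M(a)=\kappa_1\,(Na)^{n-1}\prod_\fl\alpha_\fl(a)
\end{equation}
for a constant $\kappa_1$ independent of $a$.

This is clear for $n=1$. For $n\geq2$ it is an instance of the
Siegel--Weil mass formula (cf.~\cite{BR}), and we recall the argument.
The variety $V_a$ is homogeneous under the simply connected $F$-group
$G=SL_1(D)$, and the stabilizers are forms of $SL_n$. Homogeneous
spaces of this kind satisfy the Hasse principle and real
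approximation~\cite[\S7]{Boro}. So either both sides
of~\eqref{eq:mass} vanish or there is a point $x\in V_a(F)\cap C$. Let
$H$ be its stabilizer, and let $\bA_f$ denote the finite ad\`eles of $F$.
The theorems of Kneser and Harder on $H^1$ of simply connected
groups~\cite[Ch.~6]{PR} give
\[
V_a(\bA_f)=G(\bA_f)x,\qquad V_a(F)\cap C=G(F)x .
\]
Let $U\subset G(\bA_f)$ be the compact open subgroup defining
$\Gamma_1$, and let $\hat X$ be the closure of $X$ in $V(\bA_f)$. By strong
approximation for $G$, the number $M(a)$ counts the double cosets
$g\in H(F)\backslash G(\bA_f)/U$ with $g^{-1}x\in\hat X$. The group
$H(F)$ acts freely on $G(\bA_f)/U$, because $H(F_\infty)$ is compact and
$\Gamma_1$ is torsion-free. Give $H$ the Tamagawa measure that is the
quotient of a fixed gauge form on $G$ by $dx/d\nu$. Up to a constant
independent of $a$, we obtain
\[
M(a)\vol(U)=\vol\bigl(H(F)\backslash H(\bA_f)\bigr)\prod_\fl\alpha_\fl(a).
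\]
The Tamagawa number of $H$ is $1$~\cite{Kot}, so the first factor on
the right is $\vol(H(F_\infty))^{-1}$. At a real place, scaling $x$ by
$t$ multiplies $\nu$ by $t^n$ and $dx/d\nu$ by $t^{n(n-1)}$. This
factor is therefore proportional to $(Na)^{n-1}$, which
proves~\eqref{eq:mass}.

Let $\fl\mid f$. Then $\nu(1+fy)=1+f\Trd(y)+f^2Q(y)$ for an integral
polynomial $Q$ on $L_\fl$. By (b) and Hensel's lemma, $\alpha_\fl$ is a
constant multiple of the characteristic function of $1+\ff_\fl$.

Let $\fl\nmid f$. Every unit of $F_\fl$ is a norm from $E_\fl$, so
$\alpha_\fl(a)$ depends only on the valuation of $a$. For an integral
ideal $\fa$ prime to $f$ we may therefore define the rational number
\[
c(\fa)=(N\fa)^{n-1}\prod_{\fl\mid\fa}\alpha_\fl(\fa)/\alpha_\fl(1).
\]
Proposition~\ref{prop:local} with $w=s-n$ says that
$\sum c(\fa)N\fa^{-s}=\prod_mL^{\ff}(s-n+m,\chi^{m-1})$, one Euler
factor at a time.

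It follows that $M(a)=M(1)\,c((a))$ for integral $a\equiv1$ modulo
$\ff$, and that $M(a)=0$ otherwise. Here $M(1)$ is a positive integer.
The group $T$ acts freely on the set of such $a$, through its $n$th
powers. So $Z(s)$ is a positive integer times the sum of
$c(\fa)N\fa^{-s}$ over the trivial narrow ray class. Orthogonality of
characters completes the proof.
\end{proof}

\section{The determinant of the cyclotomic trace}\label{sec:det}

A basis of the lattice $fL$ gives affine coordinates $t_1,\dotsc,t_r$
on $V$ in which the point $1$ is the origin and $X=\bZ^r$. Put
$dx=dt_1\wedge\dotsb\wedge dt_r$ and
\[
\eta=P^{-n}\,\iota\,dx .
\]
Since $r=hn$, the $(r-1)$-form $\eta$ is closed. It is invariant under
$\Gamma$, and we use it to orient $\aM$.

The group $\Gamma$ acts on the real cone $C$ and also on the polydisc
$\bB=\{|t_i|<p\}$ over $\bC_p$. Because $p^2\mid f$, every $x\in\bB$ is
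invertible and satisfies $|P(x)-1|<1/p$. In particular $\eta$ is
analytic on $\bB$. For $v=\infty$ and $v=p$ we define
\[
\vol_v(\aM)=\langle[\eta]_v,[\aM]\rangle .
\]
For $v=\infty$ this is the ordinary volume $\int_\aM\eta>0$.

\begin{thm}\label{thm:residue}
The function $Z(s)$ has a simple pole at $s=n$ with residue
$\vol_\infty(\aM)/h$, and $Z(-k)$ is rational for all integers
$k\geq0$. There is a continuous function
$Z_p\colon\bZ_p\smallsetminus\{n\}\to\bQ_p$ such that $Z_p(-k)=Z(-k)$
for all $k\geq0$ and
\[
\lim_{s\to n}(s-n)Z_p(s)=\vol_p(\aM)/h .
\]
\end{thm}

The proof is given in Section~\ref{sec:residue}. The next result
expresses the two volumes in terms of regulators.

\begin{prop}\label{prop:volume}
There is an algebraic number $A$ such that
\[
\vol_\infty(\aM)=A\prod_{m=1}^na_m^d\,R_{m,\infty},\qquad
\vol_p(\aM)=A\prod_{m=1}^n(a'_m)^d\,R_{m,p}.
\]
\end{prop}

\begin{proof}
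For $\sigma\in\Sigma$, let $\theta_m^\sigma$ be the image under
$\sigma$ of the $E$-valued form $\Trd((x^{-1}dx)^{2m-1})$ on $V$. It is
closed, $\Gamma$-invariant, and defined over $\bar\bQ$. We have
$V\otimes\bar\bQ\cong\prod_{\sigma}M_n(\bar\bQ)$, and $\theta^\sigma_m$
is the form $\theta_m$ on the factor indexed by $\sigma$.

The forms $\theta_1,\dotsc,\theta_n$ are exterior generators of the
cohomology of $\mathfrak{gl}_n$. Their product is thus a non-zero
multiple of the invariant volume form $dx/\det(x)^n$. Also
$\iota\theta_m=0$ for $m\geq2$. Hence there is $A_1\in\bar\bQ$ with
\[
\eta=A_1\cdot\iota\Bigl(\bigwedge_\sigma\theta_1^\sigma\Bigr)\wedge
\bigwedge_{m=2}^n\bigwedge_\sigma\theta_m^\sigma .
\]

We have $\theta_1^\sigma=d\log\sigma\nu$ and $\iota\theta_1^\sigma=n$.
The class $[\theta_1^\sigma]_v$ is the homomorphism
$(g,t)\mapsto n\log_v\sigma t$, and these $d$ classes sum to zero. So
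the class of $\iota(\bigwedge\theta_1^\sigma)$ is $R_{1,v}$ times a
class in the top cohomology group $H^{d-1}(T;\bQ)$ that does not depend
on $v$. By the K\"unneth formula, we now need only the restrictions to
$\Gamma_1$ of the classes $[\theta_m^\sigma]_v$ for $m\geq2$.

Left multiplication on the projective $\aO_E$-module $\aO_D$ gives a
homomorphism $\lambda\colon\Gamma_1\to GL(\aO_E)$. By the Milnor--Moore
theorem, the primitive classes in $H^{2m-1}(GL(\aO_E);\bC_v)$ correspond
to homomorphisms $K_{2m-1}(\a O_E)\to\bC_v$. Let $\beta^\sigma_{m,v}$
correspond to $r_{m,v}\circ\sigma$. We claim that on $\Gamma_1$,
\begin{equation}\label{eq:classes}
n[\theta_m^\sigma]_\infty=a_m\lambda^*\beta^\sigma_{m,\infty},\qquad
n[\theta_m^\sigma]_p=a'_m\lambda^*\beta^\sigma_{m,p}.
\end{equation}
After extension of scalars along $\sigma$, the representation $\lambda$
becomes the sum of $n$ copies of a splitting $\rho_\sigma$ of $D$. The
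first equation therefore follows from Theorem~\ref{thm:forms}(1).

For the second, choose $\rho_\sigma$ to carry $\aO_D$ into $M_n(\aO_k)$
for some finite extension $k$ of $\bQ_p$. Then
$\rho_{\bar\sigma}(g)=\rho_\sigma(g^*)^{\mathsf T}$ is a splitting along
$\bar\sigma$, and
\[
\rho_\sigma(gxg^*)=\rho_\sigma(g)\,\rho_\sigma(x)\,\rho_{\bar\sigma}(g)^{\mathsf T}.
\]
Consider the action $x\mapsto g_1xg_2^{\mathsf T}$ of two copies of
$1+p^2M_n(\aO_k)$ on a polydisc around the identity matrix. Lazard's
isomorphism takes the class $[\theta_m]_p$ for this action to the
pullback of $\theta_m$ along $(g_1,g_2)\mapsto g_1g_2^{\mathsf T}$. The
class of $\theta_m$ is primitive, and transposition multiplies it by
$(-1)^{m-1}$. Hence
\[
[\theta_m^\sigma]_p=\rho_\sigma^*b_m+(-1)^{m-1}\rho_{\bar\sigma}^*b_m .
\]
Complex conjugation acts rationally on $K_{2m-1}(\aO_E)$ by
$(-1)^{m-1}$, so
$\beta^{\bar\sigma}_{m,p}=(-1)^{m-1}\beta^\sigma_{m,p}$.
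Theorem~\ref{thm:forms}(2) now gives the second equation
in~\eqref{eq:classes}.

Let $y_{m,1},\dotsc,y_{m,d}\in H^{2m-1}(GL(\aO_E);\bQ)$ be the primitive
classes dual to the $\xi_{m,j}$. Then
$\beta_{m,v}^\sigma=\sum_jr_{m,v}(\sigma\xi_{m,j})\,y_{m,j}$. These
classes have odd degree, so
\[
\prod_{\sigma\in\Sigma}\beta^\sigma_{m,v}=R_{m,v}\cdot y_{m,1}\dotsm y_{m,d}.
\]
Thus $[\eta]_v$ is the product of regulators and constants in the
statement, multiplied by a class in $H^{r-1}(\Gamma;\bar\bQ)$ that does
not depend on $v$. Let $A$ be the value of that class on $[\aM]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $e$ be the non-zero rational number
\[
e=\prod_{m=1}^n\prod_{\fl\mid f}\bigl(1-\chi^{m-1}(\fl)N\fl^{-m}\bigr).
\]
In Theorem~\ref{thm:siegel}, the only factor with a pole at $s=n$ is the
one with $\psi=1$ and $m=1$. The residue of $Z(s)$ is therefore
$\kappa e\prod_m\aL_{m,\infty}$.

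Now let $s=-k$, with $k\geq1$ and $k\equiv-n$ modulo $p-1$.
By~\eqref{eq:DR},
\[
Z_p(s)=\kappa\sum_\psi\prod_{m=1}^nL_p^{\ff}(s-n+m,\psi\chi^{m-1}\omega^{1-m}).
\]
Let $s$ tend to $n$ in $\bZ_p$ through such values. Again only the
factor with $\psi=1$ and $m=1$ can have a pole. For $\fl\nmid p$, the
Euler factor removed from $L_p(s,\chi^{m-1}\omega^{1-m})$ has the value
$1-\chi^{m-1}(\fl)N\fl^{-m}$ at $s=m$. The residue of $Z_p(s)$ is
therefore $\kappa e\prod_m\aL_{m,p}$.

Theorem~\ref{thm:residue} and Proposition~\ref{prop:volume} now give
\[
h\kappa e\prod_m\aL_{m,\infty}=A\prod_ma_m^dR_{m,\infty},\qquad
h\kappa e\prod_m\aL_{m,p}=A\prod_m(a'_m)^dR_{m,p}.
\]
Solving the first equation for $A$ and substituting in the second, we get
\begin{equation}\label{eq:almost}
\prod_{m=1}^n\aL_{m,p}=\Bigl(\prod_{m=1}^n\frac{a'_m}{a_m}\Bigr)^{d}\prod_{m=1}^nq_mR_{m,p}.
\end{equation}

The rational number in parentheses does not depend on $E$ or $p$, so we
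may evaluate it for $E=\bQ(i)$ and $p=3$. In that case~\eqref{eq:conj}
is known for all $m$~\cite[\S4]{BBJR}. Moreover no $\aL_{m,3}$
vanishes. Indeed, the character $\chi^{m-1}\omega^{1-m}$ is either
trivial or the quadratic character $\chi_{12}$ of conductor $12$, and
the values $\zeta(-1)=-1/12$ and $L(-1,\chi_{12})=-2$ show that the two
corresponding Iwasawa power series are units. So the number in
parentheses in~\eqref{eq:almost} is $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:beilinson}]
For $m\leq n$, the product $\prod_{j<m}q_jR_{j,p}$ is non-zero. Divide
Theorem~\ref{thm:main} for $m$ by Theorem~\ref{thm:main} for $m-1$.
\end{proof}

\section{The orders of the $K$-groups}\label{sec:orders}

In this section we prove Theorem~\ref{thm:licht}. The passage from a
formula of the type~\eqref{eq:conj} to orders of cohomology groups is a
known one (cf.~\cite{KNF,Nic}); we include it in order to account for
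all the factors.

Let $n\geq2$. For an integer $k$ and $\psi\in\{1,\chi\}$, let
$H^i(k,\psi)$ be the $\psi$-eigenspace of
$H^i_{\text{\'et}}(\aO_E[1/p],\bZ_p(k))$. We use three published results.

First, by the Quillen--Lichtenbaum conjecture, proved by Rost and
Voevodsky~\cite{Voe}, the \'etale Chern character identifies the
$\psi$-eigenspace of $K_{2n-i}(\aO_E)\otimes\bZ_p$ with $H^i(n,\psi)$
for $i=1,2$.

Second, Wiles' proof of the main conjecture~\cite{Wil} and the usual
descent~\cite{BN} give the following. If $k\neq0$, $\psi=\chi^k$, and
$L_p(1-k,\psi\omega^k)\neq0$, then the groups $H^i(k,\psi)$ are finite and
\begin{equation}\label{eq:wiles}
|L_p(1-k,\psi\omega^k)|_p^{-1}=\#H^2(k,\psi)/\#H^1(k,\psi).
\end{equation}

Third, let $k'$ be an unramified extension of $\bQ_p$ with residue field
of order $q$. Transport the Haar measure on $k'$ for which $\aO_{k'}$ has
volume $1$ to $H^1(k',\bZ_p(n))$ by the exponential map.
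Bloch and Kato~\cite[Th.~4.2]{BK} show that the total measure is
\begin{equation}\label{eq:BK}
|(n-1)!|_p^{[k':\bQ_p]}\cdot|1-q^{-n}|_p^{-1}\cdot\#H^2(k',\bZ_p(n)).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:licht}]
Put $\psi=\chi^{n-1}$ and $H^i=H^i(n,\psi)$. Let $H^i_{\loc}$ be the
$\psi$-eigenspace of $H^i(E\otimes\bQ_p,\bZ_p(n))$, and let $\Eul$ be
the denominator in the definition of $\aL_{n,p}$. By
Theorem~\ref{thm:beilinson},
\begin{equation}\label{eq:Lp}
L_p(n,\psi\omega^{1-n})=\Eul\cdot q_nR_{n,p}\neq0 .
\end{equation}
So~\eqref{eq:wiles} applies with $k=1-n$. Tate--Poitou duality gives an
exact sequence
\[
0\to H^1\to H^1_{\loc}\to H^2(1-n,\psi)^\vee\to H^2\to H^2_{\loc}\to H^1(1-n,\psi)^\vee\to0,
\]
where $(-)^\vee$ is the Pontryagin dual. Therefore
\begin{equation}\label{eq:index}
|L_p(n,\psi\omega^{1-n})|_p^{-1}=[H^1_{\loc}:H^1]\cdot\#H^2/\#H^2_{\loc}.
\end{equation}

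Apply~\eqref{eq:BK} to the completions of $F$, and when $\psi=\chi$ also
to those of $E$ and divide. This shows that $H^1_{\loc}$ has measure
$|(n-1)!|_p^d\,|{\Eul}|_p^{-1}\,\#H^2_{\loc}$. Since $p$ is odd and
unramified in $E$, the subgroup $H^1$ has measure
$|R_{n,p}|_p\cdot\#H^1_{\tors}$. The index in~\eqref{eq:index} is the
quotient of these two measures. Substituting~\eqref{eq:Lp}, we find
\begin{equation}\label{eq:qn}
\bigl|(n-1)!^d\,q_n\bigr|_p^{-1}=\#H^2/\#H^1_{\tors}.
\end{equation}

Let $\Delta$ be the product of the discriminant of $F$ and the norm of
the conductor of $\psi$. It is prime to $p$. Up to sign and a power of
$2$, the functional equation reads
\[
L^*(1-n,\psi)=(n-1)!^d\,(2\pi)^{-(n-1)d}\,\Delta^{n-1/2}\,L(n,\psi),
\]
and $\Reg_n(E)=(2\pi)^{-(n-1)d}\,|R_{n,\infty}|$. So~\eqref{eq:qn} says
that $L^*(1-n,\psi)/\Reg_n(E)$ has the same $p$-adic valuation as
$\#H^2/\#H^1_{\tors}$. This is the part of~\eqref{eq:licht} belonging
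to the eigenspace of $\chi^{n-1}$. The part belonging to $\chi^n$ has no
regulator and is~\eqref{eq:wiles} with $k=n$. The product of the two
parts is the assertion for $E$, and the part belonging to the trivial
character is the assertion for $F$.
\end{proof}

\begin{rem}
We assumed $p$ unramified only in order to use~\eqref{eq:BK}. For any
odd $p$, Nickel~\cite{Nic} deduces the $p$-part of the Bloch--Kato
conjecture at $s=n$ from the $p$-adic Beilinson conjecture, Schneider's
conjecture, and the main conjecture. Theorem~\ref{thm:beilinson}
supplies the first of these for $L(s,\chi^{n-1})$.
\end{rem}

\section{Proof of Theorem~\ref{thm:residue}}\label{sec:residue}

The idea is to compare two equivariant cocycles on $V$. One sums a
function over the points of $X$ in a simplex, and the other integrates
it. Their difference is a coboundary, by a form of the Euler--Maclaurin
formula. We evaluate a primitive of this difference on $\aM$, and all
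of the pole comes from the integral.

Let $\Lambda=fL$. The affine group $\aG=\Lambda\rtimes\Gamma$ acts on
$V$ and preserves $X$, $dx$, and $\bB$. The subgroup $\Gamma$ fixes the
vector $0\in V$, which does not belong to $X$. Let $\aD$ be the
continuous dual of the space of rigid analytic functions on $\bB$ with
coefficients in $\bQ_p$. Let $\aP$ be the space of rational polynomials
on $V$, and for a field $K\supset\bQ$ put $\aP^*_K=\Hom(\aP,K)$.

\begin{prop}\label{prop:koszul}
Let $\mathcal N$ be $\aD$ or $\aP^*_K$. Then $H^i(\aG;\mathcal N)=0$ for
$i<r$. A class in $H^r(\aG;\mathcal N)$ is determined by restricting it
to $\Lambda$ and evaluating on the constant function $1$ and the
fundamental class of $\Lambda$.
\end{prop}

\begin{proof}
Send a functional $\mu$ to the series $\sum_J\mu(t^J)z^J/J!$ in
variables $z_1,\dotsc,z_r$. This identifies $\aP_K^*$ with the power
series ring over $K$. It identifies $\aD$ with the subring, over
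$\bQ_p$, of those series for which $|\mu(t^J)|=O(c^{|J|})$ for some
$c<p$. The $i$th basis vector of $\Lambda$ acts by multiplication by
$e^{z_i}$.

In either ring $(e^{z_i}-1)/z_i$ is a unit, since the Bernoulli numbers
are $p$-adically bounded. An element that vanishes on $z_i=0$ is
divisible by $z_i$; for $\aD$ this holds because $|1/j|_p\leq j$. So
the elements $e^{z_i}-1$ form a regular sequence, and the quotient is
the ground field, by evaluation on $1$. The Koszul complex shows that
$H^*(\Lambda;\mathcal N)$ is the ground field in degree $r$ and zero
elsewhere. Now apply the Hochschild--Serre spectral sequence.
\end{proof}

We define the two cocycles. The first is
\[
I(g_0,\dotsc,g_r)(u)=\int_{\Delta(g_0\cdot1,\dotsc,g_r\cdot1)}u\,dx,
\]
formed as in~\eqref{eq:simplex} with base point $1\in X$. It is a cocycle on
$\aG$ with values in $\aD$, and also with values in $\aP^*_\bQ$.

For the second, the Thom isomorphism gives
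\[
H^r_\aG(V_\bR,V_\bR\smallsetminus X;\bZ[X])\cong\Hom_\aG(\bZ[X],\bZ[X]).
\]
The vector $0$ is a $\Gamma$-fixed point of $V_\bR\smallsetminus X$, so the
identity homomorphism determines a relative class in
$H^r(\aG,\Gamma;\bZ[X])$. Represent it by a cocycle $S$ that vanishes on
$\Gamma$. Sending a point of $X$ to its Dirac measure, we regard $S$ as
taking values in $\aD$ or in $\aP^*_\bQ$.

On the function $1$ and the fundamental class of $\Lambda$, both $S$
and $I$ take the value $1$. By Proposition~\ref{prop:koszul} there is
a cochain $\Psi\in C^{r-1}(\aG;\aD)$, unique up to a coboundary, with
\[
d\Psi=S-I .
\]

For $s\in\bZ_p$, the function $P^{-s}=\exp(-s\log P)$ is analytic on
$\bB$. It is $\Gamma$-invariant and depends continuously on $s$.
Euler's identity gives $d(P^{-s}\iota\,dx)=(r-hs)P^{-s}dx$. So for
$s\neq n$ the cochain
\[
J_s=\frac1{r-hs}\int P^{-s}\iota\,dx\ \in\ C^{r-1}(\Gamma;\bQ_p)
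\]
satisfies $dJ_s=I(P^{-s})$. Because $S$ vanishes on $\Gamma$, the sum
$\Psi(P^{-s})+J_s$ is a cocycle on $\Gamma$. We define
\begin{equation}\label{eq:Zp}
Z_p(s)=-\bigl\langle\Psi(P^{-s})+J_s,\ [\aM]\bigr\rangle .
\end{equation}

Represent $[\aM]$ by a fixed finite cycle. The contribution of $\Psi$
to~\eqref{eq:Zp} is then continuous on all of $\bZ_p$, and so is that
of $(r-hs)J_s$. At $s=n$ the latter cochain is $\int\eta$. Since
$r-hs=-h(s-n)$, we obtain
\[
\lim_{s\to n}(s-n)Z_p(s)=\vol_p(\aM)/h .
\]

It remains to compute $Z_p(-k)$. The function $P^k$ is a polynomial, so
the same construction can be made with $\aP^*_\bQ$ in place of $\aD$. It
gives a rational number $\zeta_k$. By the uniqueness of $\Psi$ in
Proposition~\ref{prop:koszul}, the construction with $\aP^*_K$ gives the
same number for every $K$. Taking $K=\bQ_p$ and restricting functionals
from $\aD$ to polynomials, we see that $Z_p(-k)=\zeta_k$. We take
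$K=\bR$ to prove the following.

\begin{prop}\label{prop:asymp}
Let $w$ be a compactly supported smooth function on $[0,\infty)$ equal
to $1$ near $0$, and put $w_R(x)=w(P(x)^{1/h}/R)$. Then as $R\to\infty$,
\[
\sum_{x\in\Gamma\backslash(X\cap C)}P(x)^kw_R(x)-\int_{\Gamma\backslash C}P^kw_R\,dx
=\zeta_k+O(R^{-N})\qquad\text{for every $N$.}
\]
\end{prop}

\begin{proof}
Consider the homotopy fiber of the map
$C^*(\aG;\aP^*_\bR)\to C^*(\Gamma;\bR)$ given by restriction and
evaluation on $P^k$. The number $\zeta_k$ depends only on the cohomology
classes of the pairs $(S,0)$ and $(I,J_{-k})$ in this fiber. We may
therefore compute it in a de Rham model.

Let $\aE^*$ be the complex of $\Lambda$-equivariant linear maps from
$\aP$ to currents on $V_\bR$ that are smooth outside $X$. The total
complex of $C^*(\Gamma;\aE^*)$ computes $H^*(\aG;\aP^*_\bR)$. The map to
$C^*(\Gamma;\bR)$ is evaluation on $P^k$ followed by restriction to the
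point $0$. In this model $S$ and $I$ are represented by the
$\Gamma$-invariant elements
\[
u\mapsto u\,\delta_X\qquad\text{and}\qquad u\mapsto u\,dx
\]
of $\aE^r$, where $\delta_X$ is the sum of the Dirac currents at the
points of $X$. The cochain $J_{-k}$ corresponds to the form
$(r+hk)^{-1}P^k\iota\,dx$, whose restriction to $0$ vanishes. Hence for
any $\Psi$ in the total complex with $d\Psi=S-I$,
\begin{equation}\label{eq:zetak}
\zeta_k=-\bigl\langle\Psi(P^k)|_0,\ [\aM]\bigr\rangle .
\end{equation}

Every element of $\aE^*$ has a unique expression
$u\mapsto\sum_J\alpha_J\,\partial^Ju$, with $\Lambda$-periodic currents
$\alpha_J$. Let $\aE^*_0$ be the $\Gamma$-stable subcomplex in which the
zeroth Fourier coefficient of every $\alpha_J$ vanishes. It is complete
for the filtration by $|J|$. Each graded piece is a sum of copies of the
complex of currents of mean zero on the torus $V_\bR/\Lambda$ that are
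smooth away from one point. Green's operator preserves this smoothness
condition and shows that the latter complex is acyclic. So $\aE_0^*$ is
acyclic. Since $\delta_X-dx$ has mean zero, we can choose $\Psi$ with
values in $\aE^*_0$.

Choose a smooth function $\rho$ on $C$, homogeneous of degree $0$ and
compactly supported modulo scaling, whose translates $\rho_\gamma$ by
$\Gamma$ sum to $1$. The \v Cech--de Rham collating formula
\[
\beta=\sum_j\ \sum_{\gamma_0,\dotsc,\gamma_j}\pm\,\rho_{\gamma_0}\,d\rho_{\gamma_1}\wedge\dotsb\wedge
d\rho_{\gamma_j}\wedge\Psi(\gamma_0,\dotsc,\gamma_j)(P^k)
\]
defines an invariant $(r-1)$-current on $C$ with
$d\beta=P^k(\delta_X-dx)$. It is smooth where $P<1$.

Integrate $\beta$ over the copy of $\aM$ where $P^{1/h}=\varepsilon$,
and let $\varepsilon\to0$. The forms $\rho_\gamma$ and $d\rho_\gamma$
are invariant under scaling, and the values of $\Psi$ are smooth at
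$0$. So only the terms with $j=r-1$ survive, and the limit is
$\langle\Psi(P^k)|_0,[\aM]\rangle$. Stokes' theorem
and~\eqref{eq:zetak} now give
\[
\int_{\Gamma\backslash C}w_R\,P^k(\delta_X-dx)=\zeta_k-\int_{\Gamma\backslash C}dw_R\wedge\beta .
\]
Unfold the last integral using $\rho$. It becomes a finite sum of
terms, each a power of $R$ times the value of a periodic current of
mean zero on the dilate by $R$ of a fixed smooth form with compact
support. The Fourier coefficients of a periodic current grow at most
polynomially, and the Fourier transform of the test form decays
rapidly. So each term is $O(R^{-N})$ for every $N$.
\end{proof}

We can now finish the proof of Theorem~\ref{thm:residue}. Let
$\tilde w(u)=\int_0^\infty w(t)t^{u-1}\,dt$. It is meromorphic, with a
simple pole of residue $1$ at $u=0$. In polar coordinates, the integral
in Proposition~\ref{prop:asymp} is
\[
\vol_\infty(\aM)\,\tilde w(r+hk)\,R^{r+hk}.
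\]
Denote the sum in that proposition by $\Theta(R)$. It vanishes for
small $R$, and when the real part of $u$ is large,
\[
\int_0^\infty\Theta(R)\,R^{-u-1}\,dR=\tilde w(u)\,Z(u/h-k).
\]
By the proposition, the left side continues meromorphically in $u$. Its
residue at $u=0$ is $\zeta_k$, and its residue at $u=r+hk$ is
$\vol_\infty(\aM)\tilde w(r+hk)$. Take $w\geq0$, so that
$\tilde w(r+hk)\neq0$. We conclude that $Z(-k)=\zeta_k=Z_p(-k)$, and
that $Z(s)$ has residue $\vol_\infty(\aM)/h$ at $s=n$.\qed

\section{The injectivity hypothesis}\label{sec:hyp}

This section gives ways to verify the hypothesis of
Theorems~\ref{thm:beilinson} and~\ref{thm:licht}. By
Theorem~\ref{thm:main}, the cyclotomic trace of $\aO_E$ is rationally
injective in degrees at most $2n-1$ exactly when
$\aL_{1,p},\dotsc,\aL_{n,p}$ are all non-zero. The Kummer congruences
give a sufficient condition involving only classical $L$-values.

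\begin{cor}
Let $n\geq2$, and let $p>n+1$ be a prime unramified in $E$. Suppose that
the rational numbers
\[
p\,\zeta_F(2-p)\qquad\text{and}\qquad L(m+1-p,\chi^{m-1})\quad(2\leq m\leq n)
\]
are $p$-adic units. Then \eqref{eq:conj} holds for all $m\leq n$, and the
$p$-part of~\eqref{eq:licht} holds for $E$ and for $F$.
\end{cor}

\begin{proof}
For $2\leq m\leq n$, the character $\chi^{m-1}\omega^{1-m}$ is
non-trivial and has order prime to $p$. By~\cite{DR}, its $p$-adic
$L$-function is an integral power series in $(1+p)^{1-s}-1$. Its value
at $s=m+1-p$ is a unit by~\eqref{eq:DR}, so it has no zeros. The same
argument applies to $((1+p)^{1-s}-1)L_p(s,1)$, using its value at
$s=2-p$.
\end{proof}

A totally real field $F$ is called \emph{$p$-rational} if its cyclotomic
$\bZ_p$-extension is its maximal abelian pro-$p$ extension unramified
outside $p$.

\begin{cor}
Let $F$ be a $p$-rational totally real field containing the maximal real
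subfield of $\bQ(\mu_p)$, and let $E=F(\mu_p)$. Then the $p$-adic
Beilinson conjecture~\eqref{eq:conj} holds for all $m\geq1$.
\end{cor}

\begin{proof}
Here $\chi=\omega$, so every $\aL_{m,p}$ is a non-zero multiple of a
value or the residue of the single function $L_p(s,1)$. By Nakayama's
lemma, the $p$-ramified Iwasawa module of $F$ vanishes. By~\cite{Wil},
the function $L_p(s,1)$ then has a pole at $s=1$ and no zeros.
\end{proof}

For $p=3$ the condition on the subfield is empty. Every finite Galois
$3$-extension of $\bQ$ unramified outside $3$ and $7$ is totally real
and $3$-rational~\cite{Mov}. The Galois group of the compositum of these
extensions is a non-abelian semidirect product $\bZ_3\rtimes\bZ_3$. So
the corollary applies to infinitely many non-abelian fields.

\end{document}
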